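\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\d}{{\rm d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Focal conic singularities in smectic liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
Under the microscope, a smectic liquid crystal shows ellipses and hyperbolas, each of which passes through a focus of its partner. The classical explanation of these \emph{focal conics} assumes that the layers are exactly equidistant and smooth away from curves. We derive them from an energy bound alone. For the three-dimensional Aviles--Giga energy with penetration length $h$, we prove that sequences with energy $O(h^2\ln\frac1h)$, the cost of a line defect, are compact. In every limit, almost all layer normals that begin and end inside the sample belong to focal conic domains. For the Dirichlet problem we deduce that this energy scaling is possible only if the boundary is a canal surface, and that a smaller one occurs only for balls.
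\end{abstract}

\section{Introduction}
A smectic liquid crystal is a stack of fluid layers which bend easily but resist any change of their spacing. When the layers cannot lie flat, one sees a pattern of dark curves. Friedel and Grandjean \cite{FG} observed in 1910 that these are pairs of conics in perpendicular planes, each passing through a focus of the other. The accepted explanation is geometric. Equidistant layers have common straight normals, and they become singular on two focal surfaces. Singular surfaces are expensive, so one postulates that both degenerate to curves. By a theorem going back to Dupin (see Maxwell \cite{Max}), the curves are then focal conics and the layers are cyclides. The energy of such a domain is of order $h^2|\ln h|$, where $h$ is the penetration length \cite{Kle}.

This argument presupposes exact spacing, smooth layers and smooth defect curves. A configuration of small energy need not have any of these properties. It might oscillate on fine scales, or contain a diverging number of weak defects. Our aim is to prove the law of focal conics assuming nothing but the size of the energy.

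\medskip

We use the functional proposed for smectics by Aviles and Giga \cite{AG}, see \eqref{energy} below. In the plane it has an extensive theory. Sequences with energy $O(h)$ are compact \cite{ADM,DKMO}, limits of sequences with energy $o(h)$ have only point defects, and in the Dirichlet problem this smaller scaling singles out discs \cite{JOP}. These results rest on entropies that are specific to two dimensions. In three dimensions, where focal conics occur, De Lellis \cite{DL} showed that the planar description of walls fails. Novack and Yan \cite{NY} list compactness as an open question, and prove it for a small-slope model under additional hypotheses, among them a sign condition on the curvature of the layers. We know of no published compactness theorem for \eqref{energy} in three dimensions beyond the range $O(h^2)$ covered by Rellich's theorem, and that range excludes line defects.

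\medskip

Our approach comes from a problem for thin elastic sheets with the same energy scaling. In their study of d-cones, which continues \cite{BKN}, M\"uller and Olbermann \cite{MO} use that a fibre with little stretching, whose end points are as far apart as its length permits, must be almost straight. Such taut fibres fix the configuration on each dyadic scale, and each scale contributes energy of order $h^2$. In a smectic the taut fibres are the normals to the layers. In contrast to \cite{MO}, their end points are not prescribed. We have to show that the fibres exist, and then use their tautness to find out where they end.

\section{Setting and statement of the main theorems}
Let $\Omega\subset\R^3$ be a bounded domain. For $u\in W^{2,2}(\Omega)$, whose level sets represent the layers, we put
\begin{equation}\label{energy}
E_h(u)=\int_\Omega\left((|\nabla u|^2-1)^2+h^2|\nabla^2u|^2\right)\d x\,.
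\end{equation}
Let $\mathcal A(\Omega)$ be the set of all $u\in W^{2,1}_{\rm loc}(\Omega)$ with $|\nabla u|=1$ a.e.\ and
\[
[u]_{\Omega'}:=\sup_{M>0}\,M\int_{\Omega'}(|\nabla^2u|-M)_+\,\d x<\infty
\qquad\text{for all }\Omega'\Subset\Omega\,.
\]
The last condition says that $\nabla^2u$ is locally in weak $L^2$.

\begin{theorem}\label{thm:compact}
Suppose that $E_h(u_h)\le\Lambda h^2\ln\frac1h$ for a sequence $h\to0$. Then there is $u\in\mathcal A(\Omega)$ such that a subsequence of $\nabla u_h$ converges to $\nabla u$ in $L^4(\Omega)$. Moreover $[u]_{\Omega'}\le C(\Omega',\Omega)(1+\Lambda)$.
\end{theorem}

Let $u\in\mathcal A(\Omega)$. We call an oriented segment \emph{taut} if $u$ increases along it at unit rate. A \emph{fibre} is a maximal open taut segment in $\Omega$. Distinct fibres are disjoint. For $x$ on a fibre, $p(x)$ and $q(x)$ denote its lower and upper end points. We write $\kappa_1(x)\le\kappa_2(x)$ for the eigenvalues of $\nabla^2u(x)$ on $\nabla u(x)^\perp$. They are the principal curvatures of the layer.

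A \emph{pair of focal conics} consists of two curves $P,Q$ and a function $g$ on $P\cup Q$. Up to a rigid motion, an additive constant in $g$, and the exchange of $(P,Q,g)$ with $(Q,P,-g)$, they are given either by
\begin{equation}\label{ellipse}
\begin{aligned}
p&=(a\cos\xi,\,b\sin\xi,\,0),& g(p)&=c\cos\xi,\\
q&=(c\cosh\eta,\,0,\,b\sinh\eta),& g(q)&=a\cosh\eta
\end{aligned}
\end{equation}
with $b>0$, $c\ge0$ and $a=\sqrt{b^2+c^2}$, or by
\begin{equation}\label{parabola}
\begin{aligned}
p&=\Big(\xi,\,0,\,\frac{\xi^2}{4f}\Big),& g(p)&=-\frac{\xi^2}{4f},\\
q&=\Big(0,\,\eta,\,f-\frac{\eta^2}{4f}\Big),& g(q)&=f+\frac{\eta^2}{4f}
\end{aligned}
\end{equation}
with $f>0$. Here $\xi,\eta\in\R$, and $c=0$ gives a circle and its axis. In both cases
\begin{equation}\label{string}
|q-p|=g(q)-g(p)\qquad\text{for all }p\in P,\ q\in Q\,.
\end{equation}
The surfaces orthogonal to the segments $(p,q)$ are the cyclides of Dupin. The law of focal conics is part (ii) of the next theorem.

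\begin{theorem}\label{thm:conics}
Let $u\in\mathcal A(\Omega)$.
\begin{itemize}
\item[(i)] Almost every point lies on a fibre. There is a set $S\subset\Omega$ of $\sigma$-finite length such that $p(x),q(x)\in S\cup\partial\Omega$ for a.e.\ $x$ with $\kappa_1(x)\ne\kappa_2(x)$.
\item[(ii)] If $\Omega$ is convex, there are at most countably many pairs of focal conics $(P_i,Q_i)$ with the following properties. Every open segment from $P_i\cap\Omega$ to $Q_i\cap\Omega$ is a fibre, and a.e.\ $x$ with $p(x),q(x)\in\Omega$ lies on one of these segments.
\end{itemize}
\end{theorem}

A fibre with both ends in $\Omega$ has a convex neighbourhood in $\Omega$. Hence almost all such fibres join focal conics in any domain. The simplest example is the distance function of a circle, whose mollification at scale $h$ satisfies the hypothesis of Theorem \ref{thm:compact}.

For the Dirichlet problem let $\partial\Omega$ be smooth, with inner normal $n$ and principal curvatures $k_1\ge k_2$ (positive for a ball). Set
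\begin{gather*}
V_\Omega=\{u\in W^{2,2}(\Omega):u=0,\ \nabla u=n\text{ on }\partial\Omega\},\\
e(\Omega)=\liminf_{h\to0}\frac{\inf_{V_\Omega}E_h}{h^2\ln(1/h)}\,.
\end{gather*}

\begin{theorem}\label{thm:dirichlet}
We have $e(\Omega)=0$ if and only if $\Omega$ is a ball. If $e(\Omega)<\infty$, then $\partial\Omega$ is a canal surface, in the sense that $k_1$ is constant along its lines of curvature in $\{k_1>k_2\}$. Every sequence in $V_\Omega$ with energy $O(h^2\ln\frac1h)$ converges to $\dist(\cdot,\partial\Omega)$ in $W^{1,4}(\Omega)$.
\end{theorem}

Thus $0<e(\Omega)<\infty$ for a solid torus of revolution, while $e(\Omega)=\infty$ for an ellipsoid with three different axes.

\bigskip

Theorem \ref{thm:conics} extends the theorem of Dupin and Maxwell from smooth configurations to all limits of logarithmic energy. The closest result for nonsmooth solutions that we know is due to Caffarelli and Crandall \cite{CC}. It concerns singular sets of zero length and therefore excludes line defects. Theorem \ref{thm:dirichlet} is a three-dimensional counterpart of the characterization of discs in \cite{JOP}. None of our results uses minimality or the Euler--Lagrange equation.

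The proof has three parts. We first select a scale that carries only a bounded share of the logarithmic energy. At this scale the Hessian satisfies the Riccati equation of straight fibres up to a controlled error, and this yields Theorem \ref{thm:compact} (Section \ref{sec:compact}). Next we construct the fibres and show that they end at conical points, which form a one-dimensional set (Lemma \ref{lem:key}). Finally, a two-parameter family of segments between two one-dimensional sets must contain many triples with a common end, and this forces both sets onto conics (Section \ref{sec:conics}).

\section{Weak $L^2$ estimate of $\nabla^2u$}\label{sec:compact}
Let $\varphi\ge0$ be a radial mollifier supported in $B_1$, and write $f_\rho=f*\varphi_\rho$. Given $u\in W^{2,2}(\Omega)$ and $\rho>0$, we set $m=(\nabla u)_\rho$, $A=\nabla m$ and
\[
\beta(x)^2=\frac1{\rho^2}\fint_{B_\rho}\Big(|\nabla u(x+z)-m(x)-A(x)z|^2+\big||\nabla u(x+z)|^2-1\big|\Big)\d z\,.
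\]
The choice of $\rho$ uses the $L^2$ case of Dorronsoro's square function estimate \cite{Dor}.

\begin{lemma}\label{lem:scale}
Let $u_h$ be as in Theorem \ref{thm:compact} and $\Omega_0\Subset\Omega$. For small $h$ there is $\rho\in[h^{1/4},h^{1/8}]$ such that, for $u=u_h$ and with a universal constant $C$,
\[
\int_{\Omega_0}\beta^2\,\d x\le C\Lambda+o(1)
\]
and
\begin{equation}\label{bounded}
\fint_{B_\rho(x)}|\nabla u|^2\le2\qquad\text{for all }x\in\Omega_0\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $w=\chi\nabla u_h$, where $\chi\in C_c^\infty(\Omega;[0,1])$ equals $1$ near $\overline{\Omega_0}$. Then $\|\nabla w\|_{L^2}^2\le2\Lambda\ln\frac1h+O(1)$. For $|z|\le\rho$, the Fourier multiplier of $w\mapsto w(\cdot+z)-w_\rho-(\nabla w_\rho)z$ is bounded by $C\min(\rho^2|\xi|^2,1)$. We have
\[
\int_0^\infty\rho^{-2}\min(\rho^4|\xi|^4,1)\,\frac{\d\rho}\rho=|\xi|^2\,.
\]
So the integral of the first part of $\beta^2$ over $\Omega_0\times[h^{1/4},h^{1/8}]$ with respect to $\d x\,\d\rho/\rho$ is at most $C\|\nabla w\|^2_{L^2}$. The interval has logarithmic length $\frac18\ln\frac1h$, which gives a suitable $\rho$. The second part of $\beta^2$ contributes $O(\rho^{-2}E_h^{1/2})=o(1)$. Finally, \eqref{bounded} holds because $\rho^{-3}E_h\to0$.
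\end{proof}

A smooth solution of $|\nabla u|=1$ has straight gradient lines, and along them its Hessian satisfies $\dot A=-A^2$. We now estimate the error in this equation, by a variant of the commutator identity in \cite{CET}. Let $\bar A$ be the matrix obtained from $A$ by replacing an eigenvalue of least modulus with $0$. Note that $|A|/2\le|\bar A|\le|A|$.

\begin{lemma}\label{lem:riccati}
Assume \eqref{bounded}. There is a smooth vector field $G$ such that in $\Omega_0$
\begin{gather}
|m|+\rho|A|+\rho\beta\le C,\qquad|\nabla A|\le C\beta/\rho,\qquad|G|\le C\rho|A|\beta,\label{r1}\\
|m\cdot\nabla A_{ij}+(A^2)_{ij}+\partial_iG_j|\le C\beta^2,\label{r2}\\
|A|\,|A-\bar A|\le C\beta^2.\label{r3}
\end{gather}
\end{lemma}

\begin{proof}
Put $H_{kl}(x)=\int\varphi_\rho(z)z_l\,\partial_ku(x+z)\,\d z$ and $G_j=A:\partial_jH$. Fix $x_0\in\Omega_0$, and let $A_0=A(x_0)$, $l(x)=m(x_0)+A_0(x-x_0)$ and $R=\nabla u-l$. Then $m=l+R_\rho$, and $l$ contributes only a constant to $H$. Since $\fint_{B_\rho(x_0)}|R|^2\le\rho^2\beta(x_0)^2$, we have at $x_0$
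\[
|\nabla^kR_\rho|\le C\rho^{1-k}\beta\quad(k=0,1,2),\qquad|\nabla^kH|\le C\rho^{2-k}\beta\quad(k=1,2).
\]
Together with \eqref{bounded} this gives \eqref{r1}. Expanding the variance $(|\nabla u|^2)_\rho-|m|^2$, we find
\[
|m|^2=\text{const}-2A_0:H+\Big[(|\nabla u|^2-1)_\rho-(|R|^2)_\rho+|R_\rho|^2\Big].
\]
At $x_0$ the bracket has first derivatives $O(\rho\beta^2)$ and second derivatives $O(\beta^2)$. Moreover $A_0:\partial_{ij}H=\partial_iG_j+O(\beta^2)$ there. As $m$ is a gradient, $\frac12\partial_{ij}|m|^2=m\cdot\nabla A_{ij}+(A^2)_{ij}$, and \eqref{r2} follows. The first derivatives give
\[
|Am|\le C\rho(|A|\beta+\beta^2)\,.
\]
We also have $\fint_{B_\rho(x_0)}||l|^2-1|\le C\rho\beta$. All norms on the space of quadratic polynomials are equivalent, so
\[
\big||m|^2-1\big|+\rho^2|A|^2\le C\rho\beta\,.
\]
If $|m|\le\frac12$, then $\rho\beta\ge c$, hence $|A|\le C\beta$ and \eqref{r3} holds. Otherwise $|A-\bar A|\le2|Am|$, and \eqref{r3} follows from $\rho|A|^2\le C\beta$ and $\rho|A|\le C$.
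\end{proof}

For a function $F$ on symmetric matrices we define
\[
\mathcal LF(A)=F(A)\tr A-DF(A):A^2\,.
\]

\begin{lemma}\label{lem:test}
Assume \eqref{bounded}. Let $F$ be smooth away from $0$, with $|D^kF(A)|\le C_F|A|^{1-k}$ for $k=0,1,2$, and set $F(0)=\mathcal LF(0)=0$. Then for $\phi\in C_c^1(\Omega_0;[0,1])$,
\[
\int\big(\phi\,\mathcal LF(\bar A)+F(A)\,m\cdot\nabla\phi\big)\d x\le CC_F\int_{\Omega_0}\big(\beta^2+|\nabla\phi|\beta\big)\d x\,.
\]
\end{lemma}

\begin{proof}
Cutting off $F$ at $|A|\sim\varepsilon$ changes $C_F$ by a universal factor. Letting $\varepsilon\to0$ at the end, we may assume that $F$ vanishes near $0$. By \eqref{r2},
\[
\operatorname{div}(F(A)m)=\mathcal LF(A)-D_{ij}F(A)\,\partial_iG_j+O(C_F\beta^2)\,.
\]
We multiply by $\phi$ and integrate by parts, both on the left and in the term containing $G$. By \eqref{r1} we have $|\nabla(DF(A))|\,|G|\le CC_F\beta^2$ and $|G|\le C\beta$. Since $|D\mathcal LF(A)|\le CC_F|A|$, estimate \eqref{r3} allows us to replace $\mathcal LF(A)$ with $\mathcal LF(\bar A)$.
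\end{proof}

It remains to choose $F$, and here the dimension enters. Write $\sigma=\tr A/|A|$. If $A\ne0$ has at most two nonzero eigenvalues, then $|\sigma|\le\sqrt2$ and $\tr A^3=\frac12|A|^3\sigma(3-\sigma^2)$. Along $\dot A=-A^2$ we therefore have
\[
\frac{\d}{\d t}|A|=-\tfrac12|A|^2\sigma(3-\sigma^2),\qquad\dot\sigma=\tfrac12|A|(\sigma^2-1)(2-\sigma^2)\,.
\]
For such $A$ and for $F=|A|\,\psi(\sigma)\,\chi(|A|)$ this gives
\begin{equation}\label{LF}
\mathcal LF=\tfrac12|A|^2(\sigma^2-1)\big[\sigma\psi+(2-\sigma^2)\psi'\big]\chi-\tfrac12|A|^3\sigma(3-\sigma^2)\,\psi\,\chi'\,.
\end{equation}
If $\psi=\sqrt{2-\sigma^2}\,\Gamma(\sigma)$, the square bracket equals $(2-\sigma^2)^{3/2}\Gamma'$.

\begin{proof}[Proof of Theorem \ref{thm:compact}]
{\bf 1.} For $\psi_0=\sigma^3-2\sigma$, formula \eqref{LF} reads
\[
\mathcal L(|A|\psi_0)=|A|^2(\sigma^2-1)^2(2-\sigma^2)\ge0\,.
\]
Let $\Gamma$ be smooth, odd and nondecreasing on $(-\sqrt2,\sqrt2)$, equal to $1$ on $[\frac12,1]$ and equal to $(2-\sigma^2)^{-1/2}$ near $\sqrt2$. Then $\psi_1=\sqrt{2-\sigma^2}\,\Gamma$ extends smoothly to $\R$. For $M>0$ put
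\[
F_M(A)=|A|\Big(\psi_1(\sigma)\,(1+|A|/M)^{-1/2}+C_0\,\psi_0(\sigma)\Big).
\]
These functions satisfy the hypothesis of Lemma \ref{lem:test} uniformly in $M$.

Consider \eqref{LF} for the part containing $\psi_1$. The first term is nonnegative for $|\sigma|\ge\frac12$, and it is always at least $-C|A|^2$. The second term is nonnegative, and it is at least $cM^{1/2}|A|^{3/2}$ if $|\sigma|\ge\frac12$ and $|A|\ge M$. For $|\sigma|\le\frac12$ the part containing $\psi_0$ dominates, once $C_0$ is a large universal constant. Hence
\[
\mathcal LF_M(A)\ge cM^{1/2}|A|^{3/2}\,\mathbf 1_{\{|A|\ge M\}}\qquad\text{if }\det A=0\,.
\]

{\bf 2.} Let $\Omega'\Subset\Omega''\Subset\Omega_0\Subset\Omega$, and take $\rho$ from Lemma \ref{lem:scale}. Lemma \ref{lem:test} yields
\[
M^{1/2}\int_{\{|A|\ge2M\}}\phi\,|A|^{3/2}\,\d x\le C\int_{\Omega_0}\big(\beta^2+|\nabla\phi|(\beta+|A|)\big)\d x\,.
\]
First take $M=1$ and $\phi=\eta^3$ with $\eta=1$ on $\Omega''$. By Young's inequality, $|\nabla\phi||A|\le\varepsilon\phi|A|^{3/2}+C_\varepsilon|\nabla\eta|^3$. Absorbing this term, we get $\int_{\Omega''}|A|^{3/2}\le C(1+\Lambda)$. Now take $\phi$ supported in $\Omega''$ and equal to $1$ on $\Omega'$. This gives
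\begin{equation}\label{weak}
M\int_{\Omega'}(|A|-2M)_+\,\d x\le C(1+\Lambda)\qquad\text{for all }M>0\,.
\end{equation}

The fields $m$ are bounded in $W^{1,3/2}(\Omega'')$, and
\[
\|m-\nabla u_h\|_{L^2(\Omega'')}^2\le C\rho^2\Lambda\ln\tfrac1h\to0\,.
\]
By Rellich's theorem and a diagonal argument, a subsequence of $\nabla u_h$ converges a.e.\ in $\Omega$ to a gradient $\nabla u$. Since $|\nabla u_h|^2\to1$ in $L^2(\Omega)$, we have $|\nabla u|=1$ and the convergence holds in $L^4(\Omega)$. The left side of \eqref{weak} is convex in $A$, so the bound passes to the weak limit $\nabla^2u$.
\end{proof}

\section{Fibres and their end points}
Throughout this section $u\in\mathcal A(\Omega)$, and constants may depend on $u$. Each statement about upper ends has a counterpart for lower ends, obtained by passing to $-u$. For $x$ on a fibre we put
\[
\tau_+(x)=|q(x)-x|,\qquad\tau_-(x)=|x-p(x)|,\qquad L=\tau_++\tau_-\,,
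\]
and elsewhere $\tau_\pm=0$.

A taut fibre pins the function in its neighbourhood. Let $\omega$ be the direction of the fibre through $x$, and let $0<s_\pm\le\tau_\pm(x)$. Suppose that $x+z$ and $x\pm s_\pm\omega$ lie in a convex subset of $\Omega$. There $u$ is $1$-Lipschitz, and comparing the three values gives
\begin{equation}\label{pin}
-\frac{|z|^2}{2s_+}\le u(x+z)-u(x)-\omega\cdot z\le\frac{|z|^2}{2s_-}\,.
\end{equation}
In particular $\nabla u(x)=\omega$, which is why distinct fibres are disjoint.

To produce fibres we apply the idea of \cite{MO} to the gradient lines of a mollification. Along most of them the increment of $u$ is almost the largest that their length permits, so they become straight in the limit.

\begin{lemma}\label{lem:long}
For $\Omega'\Subset\Omega$ there is $C$ such that for all $s>0$
\[
|\{x\in\Omega':\min(\tau_+(x),\tau_-(x))<s\}|\le Cs^2\,.
\]
\end{lemma}

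\begin{proof}
Fix $\Omega'\Subset\Omega''\Subset\Omega$. We may assume $s<\dist(\Omega',\partial\Omega'')$. Let $X_t$ be the flow of $\nabla u_\rho$. It has speed at most $1$ and Jacobian $\exp\int_0^t\Delta u_\rho(X_{t'})\,\d t'$. Let $t_*(x)$ be the first time in $[0,s]$ at which the Jacobian equals $\frac14$, and let $t_*(x)=s$ if there is none. For $f\ge0$, a change of variables gives
\begin{equation}\label{flow}
\int_{\Omega'}\int_0^{t_*(x)}f(X_t(x))\,\d t\,\d x\le4s\int_{\Omega''}f\,\d x\,.
\end{equation}
Take $f=(|\Delta u_\rho|-1/s)_+$. If $t_*(x)<s$, the inner integral is at least $\ln4-1>0$. By Jensen's inequality and the definition of $\mathcal A(\Omega)$, we have $\int_{\Omega''}f\le Cs$. Hence $|\{t_*<s\}|\le Cs^2$ for all small $\rho$.

Now let $\delta(x)=s+u(x)-\max_{\overline{B_s(x)}}u\ge0$. If $t_*(x)=s$, then
\[
\delta(x)\le2\rho+s+u_\rho(x)-u_\rho(X_s(x))=2\rho+\int_0^s(1-|\nabla u_\rho|^2)(X_t(x))\,\d t\,.
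\]
By \eqref{flow}, the integral of $\delta$ over $\{t_*=s\}$ tends to $0$ with $\rho$. Since $\delta$ does not depend on $\rho$, we conclude that $|\{\delta>0\}\cap\Omega'|\le Cs^2$. The same holds for $-u$. For $x$ outside the two exceptional sets there are $p,q\in\overline{B_s(x)}$ with $u(q)-u(p)=2s$. Then $x$ is the midpoint of a taut segment of length $2s$.
\end{proof}

Thus a.e.\ point lies on a fibre. We integrate along fibres in the way that is customary for transport rays \cite{EG,CFM}. The sets
\[
K_j=\{x:\tau_\pm(x)\ge1/j,\ \dist(x,\partial\Omega)\ge2/j\}
\]
are compact. Comparing \eqref{pin} at two nearby points shows that $\nabla u$ is Lipschitz on $K_j$. By Whitney's extension theorem there is $u_j\in C^{1,1}(\R^3)$ with $u_j=u$ and $\nabla u_j=\nabla u$ on $K_j$. We call $x\in K_j$ \emph{regular} if it is a density point of $K_j$ at which $\nabla u_j$ is differentiable with derivative $\nabla^2u(x)$. Almost every point is regular for some $j$. At such a point $\nabla^2u\,\nabla u=0$, and \eqref{pin} gives
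\begin{equation}\label{curv}
-1/\tau_+\le\kappa_1\le\kappa_2\le1/\tau_-\,.
\end{equation}
Let $\mu$ denote the measure $L^{-2}\d x$.

\begin{lemma}\label{lem:jac}
\begin{itemize}
\item[(a)] For a.e.\ $x$ with $q(x)\in\Omega$ we have $\kappa_1(x)=-1/\tau_+(x)$.
\item[(b)] If $W$ is a Borel union of fibres with upper ends in $\Omega$, then
\[
|\{x\in W:\tau_+(x)\le s\}|\le Cs^2\mu(W)
\]
with a universal constant $C$.
\item[(c)] For $\Omega'\Subset\Omega$ we have $\mu(\{x:q(x)\in\Omega'\})<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
On almost every plane $\{x_i=\text{const}\}$, almost every point of $\Omega$ is regular. Let $E$ be a Borel subset of $K_j$ in such a plane, on which $\partial_iu\ne0$. The fibres through $E$ are parametrized by the injective Lipschitz map
\[
(y,t)\mapsto y+t\nabla u_j(y),\qquad y\in E,\quad-\tau_-(y)<t<\tau_+(y)\,.
\]
Its Jacobian is
\[
J(y,t)=|\partial_iu(y)|\,(1+t\kappa_1(y))(1+t\kappa_2(y))\,,
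\]
which is positive by \eqref{curv}. Using a countable dense family of such planes, we can split the union of all fibres into countably many disjoint bundles of this kind.

Consider the fibres of a bundle that end in $\Omega'$. By Lemma \ref{lem:long}, their final pieces of length $s$ fill a volume $O(s^2)$. Dividing by $s$ and using Fatou's lemma, we get $J(y,\tau_+(y))=0$ for almost all of them. With \eqref{curv} and Fubini's theorem this proves (a).

The function $J(y,\cdot)$ is a nonnegative polynomial of degree at most two on an interval of length $L$. Hence $|\partial_tJ|\le CL^{-2}\int J\,\d t$ on that interval. As $J$ vanishes at the upper end, (b) follows.

In (c), the fibres starting on $\partial\Omega$ have $L\ge\dist(\Omega',\partial\Omega)$. On almost all others, $J$ vanishes at both ends, and so
\[
\lim_{s\to0}s^{-2}\int_{\tau_+-s}^{\tau_+}J\,\d t=3L^{-2}\int_{-\tau_-}^{\tau_+}J\,\d t\,.
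\]
We sum over the bundles and apply Fatou's lemma and Lemma \ref{lem:long} again.
\end{proof}

For $0<\delta<1$ define the compact set
\begin{multline*}
S^+_\delta=\{y\in\Omega:\dist(y,\partial\Omega)\ge\delta,\\
u(y+z)\le u(y)+(1-\delta)|z|\text{ for all }|z|<\delta\}\,,
\end{multline*}
and let $S^-_\delta$ be the corresponding set for $-u$. We call the points of $S^+=\bigcup_\delta S^+_\delta$ \emph{conical}, and we put $S^-=\bigcup_\delta S_\delta^-$. Suppose that a taut segment of length $t$ starts within distance $r$ of $S_\delta^+$, and that $r+t<\delta$. Then $t-r\le(1-\delta)(t+r)$. So for small $r$,
\begin{equation}\label{near}
\dist(x,S^+_\delta)\le r\quad\Longrightarrow\quad\tau_+(x)\le2r/\delta\,.
\end{equation}
By Lemma \ref{lem:long}, the $r$-neighbourhood of $S_\delta^\pm$ has volume $O(r^2)$. Consequently
\begin{equation}\label{cover}
S^\pm_\delta\text{ can be covered by }C_\delta/r\text{ balls of radius }r\qquad(0<r<1).
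\end{equation}

The next lemma is the heart of the proof. Near a simple focal point the fibres form a narrow fan. We open this fan by a Lorentz transformation of the graph of $u$, a symmetry of equidistant layers pointed out in \cite{ACMK}. The result is close to a straight line defect. If the given fibres do not reach conical points, they leave holes along this line. Their tautness forces the fibres inside the holes to end quickly, and this requires more mass than $\mu$ has available.

On $\R^3\times\R$ we use the form $\langle(x,t),(x',t')\rangle=x\cdot x'-tt'$.

\begin{lemma}\label{lem:key}
For a.e.\ $x$ with $q(x)\in\Omega$ and $\kappa_1(x)<\kappa_2(x)$, the point $q(x)$ is conical.
\end{lemma}

\begin{proof}
There is a countable family of convex open subsets of $\Omega$ such that each compact segment in $\Omega$ lies in one of them. So we may assume that $\Omega$ is convex, and we extend $u$ to a $1$-Lipschitz function on $\R^3$.

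Suppose that the assertion fails. By Lusin's theorem and Lemma \ref{lem:jac}(a), there is a compact set $N\subset K_j$ of regular points, with $|N|>0$, on which $p$ and $q$ are continuous and
\[
q\in\Omega\setminus S^+,\qquad-1/\tau_+=\kappa_1<\kappa_2\,.
\]
Let $\mathcal F$ be the family of fibres that meet $N$. Choose an open set $\Omega'\Subset\Omega$ containing $q(N)$.

\medskip
{\bf 1.} We label fibres by
\[
\ell(x)=\big(\nabla u(x),\,x-u(x)\nabla u(x)\big)\in\R^6\,.
\]
The label is constant on each fibre. Two distinct points with the same label are joined by a taut segment, so they lie on the same fibre.

Let $\nu_0$ be the image under $\ell$ of Lebesgue measure on $N$. Let $\nu$ be the image of $\mu$, restricted to the fibres that end in $\Omega'$ and do not belong to $\mathcal F$. These measures are mutually singular, and $\nu$ is finite by Lemma \ref{lem:jac}(c). Points whose labels lie in a ball of radius $r$ are within distance $Cr$ of a line, so such a ball has $\nu_0$-measure at most $Cr^2$. By the Besicovitch differentiation theorem there is a density point $x_0$ of $N$ with
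\begin{equation}\label{small}
\nu\big(B_r(\ell(x_0))\big)=o(r^2)\qquad\text{as }r\to0\,.
\end{equation}
After a rigid motion and the addition of a constant to $u$, which preserve \eqref{small}, we have
\[
q(x_0)=0,\quad u(0)=0,\quad x_0=-\tau e_3,\quad\nabla^2u(x_0)=\operatorname{diag}(-1/\tau,\kappa,0)\,.
\]
Here $1+\kappa\tau>0$, and $\ell(x_0)=(e_3,0)$.

\medskip
{\bf 2.} For $0<\theta<1$ define
\[
T_\theta(x,t)=\Big(\frac{x_1}\theta,\,\frac{x_2}\theta,\,\zeta-w,\,\zeta+w\Big),\qquad\zeta=\frac{t+x_3}2,\quad w=\frac{t-x_3}{2\theta^2}\,.
\]
This linear map multiplies $\langle\cdot,\cdot\rangle$ by $\theta^{-2}$ and preserves the cone $\{t\ge|x|\}$. For $0<s<1/j$ define $\Phi$ and $v$ by
\[
s^{-1}T_\theta(x,u(x))=\big(\Phi(x),v(\Phi(x))\big)\,.
\]
With $D(\omega)=\frac{1+\omega_3}2+\frac{1-\omega_3}{2\theta^2}\ge1$ we have $\partial_3\Phi_3=D(\nabla u)/s$. So $\Phi$ is a bi-Lipschitz map of $\R^3$ onto itself, $v$ is well defined and $1$-Lipschitz, and
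\begin{equation}\label{det}
\det\nabla\Phi=\frac{D(\nabla u)}{s^3\theta^2}\,.
\end{equation}
A taut segment of $u$ with direction $\omega$ is mapped to a taut segment of $v$. Its length is multiplied by $D(\omega)/s$, and its new direction $\tilde\omega$ satisfies
\begin{equation}\label{doppler}
D(\omega)(1+\tilde\omega_3)=1+\omega_3\,.
\end{equation}
A point is conical exactly when the graph near it avoids an open cone containing $\{t\ge|x|\}\setminus\{0\}$, translated to that point of the graph. This property is preserved by $T_\theta$ and by its inverse.

Let $Z$ be the image under $\Phi$ of the union of the closed fibres of $\mathcal F$. It is a compact union of taut segments of length at least $2$. Put $v_0(x)=-\sqrt{x_1^2+x_3^2}$ and $\varepsilon=10^{-3}$. We claim that if $s$ is small, then for all sufficiently small $\theta$
\begin{equation}\label{close}
|v-v_0|\le\varepsilon\quad\text{and}\quad\dist(\cdot,Z)\le\varepsilon\qquad\text{in }B_4\,.
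\end{equation}

To see this, let $a,b\in\R$ and $b_s=sb/(1+\kappa\tau)$. As $x_0$ is a density point, there are $x_\theta\in N$ with $x_\theta=x_0+\theta(-a\tau,b_s,0)+o(\theta)$. As $x_0$ is regular,
\begin{align*}
\nabla u(x_\theta)&=e_3+\theta(a,\kappa b_s,0)+o(\theta),\\
u(x_\theta)-x_\theta\cdot e_3&=\tfrac12\theta^2(-a^2\tau+\kappa b_s^2)+o(\theta^2)\,.
\end{align*}
Since $|\nabla u(x_\theta)|=1$, we also have $1-\partial_3u(x_\theta)=\frac12\theta^2(a^2+\kappa^2b_s^2)+o(\theta^2)$. Moreover $\tau_+(x_\theta)\to\tau$. Take the point of this fibre at distance $\lambda\in[0,\tau]$ from its upper end, and lift it to the graph. As $\theta\to0$, its coordinates satisfy
\begin{gather*}
x_1/\theta\to-a\lambda,\qquad x_2/\theta\to b_s(1+\kappa(\tau-\lambda)),\qquad\zeta\to-\lambda,\\
4w\to-a^2\lambda+\kappa b_s^2(1+\kappa(\tau-\lambda))\,.
\end{gather*}
We replace $\lambda$ with $s\lambda$, divide by $s$ and let $s\to0$. In this way every point
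\[
\Big(-a\lambda,\ b,\ -\big(1-\tfrac{a^2}4\big)\lambda,\ -\big(1+\tfrac{a^2}4\big)\lambda\Big),\qquad a,b\in\R,\ \lambda\ge0,
\]
is an iterated limit of points of the graph of $v$ over $Z$. These points are dense in the graph of $v_0$, so finitely many of them form an $\varepsilon/4$-net of its part over $B_4$. As $v$ is $1$-Lipschitz, \eqref{close} follows.

Every $x\in\Phi^{-1}(B_4)$ satisfies
\begin{equation}\label{box}
|x_1|+|x_2|\le Cs\theta,\qquad|x_3|\le Cs,\qquad|u(x)-x_3|\le Cs\theta^2\,.
\end{equation}
We now fix $s$ so small that, for all small $\theta$, \eqref{close} holds and $\Phi^{-1}(B_4)\subset\Omega'$.

\medskip
{\bf 3.} For $|b|\le1$ let $y_b$ be a maximum point of $v$ on the disc $\{x_2=b,\ x_1^2+x_3^2\le1\}$. By \eqref{close}, $v(y_b)\ge-\varepsilon$ and $y_b$ is within distance $2\varepsilon$ of the $x_2$-axis. Let $r_b=\dist(y_b,Z)\le\varepsilon$. We show that
\begin{equation}\label{cone}
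v(y_b+z)\le v(y_b)+r_b+\tfrac78|z|\qquad\text{for }|z|\le\tfrac12\,.
\end{equation}

Let $\bar y$ be a point of $Z$ nearest to $y_b$, and let $\tilde\omega$ be the direction of one of the segments of $Z$ that contain $\bar y$. Since $v(\bar y)\ge-2\varepsilon$ and $v\le\varepsilon$ in $B_4$, this segment extends at most $3\varepsilon$ beyond $\bar y$. Hence it contains $\bar y-\tilde\omega$, and $v(\bar y-\tilde\omega)=v(\bar y)-1$. By \eqref{close} this forces $(\tilde\omega_1^2+\tilde\omega_3^2)^{1/2}\ge1-5\varepsilon$, so $|\tilde\omega_2|\le\frac18$. Comparison with the value at $\bar y-\tilde\omega$ gives, as in \eqref{pin},
\[
v(y_b+z)\le v(y_b)+2r_b+\tilde\omega\cdot z+\tfrac12|z|^2\,.
\]
The choice of $y_b$ gives
\[
v(y_b+z)\le v(y_b)+|z_2|\,.
\]
Since $|\tilde\omega\pm e_2|\le\frac32$, the mean of these two inequalities yields \eqref{cone}.

Suppose that $r_b=0$. Then $y_b$ is a conical point of $v$, and no taut segment starts from it. So $\Phi^{-1}(y_b)$ is a conical point of $u$ and the upper end of a fibre of $\mathcal F$. This contradicts the choice of $N$. Therefore $r_b>0$ for all $b$.

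\medskip
{\bf 4.} The ball $B_{r_b}(y_b)$ does not meet $Z$. By \eqref{cone}, any taut segment starting in it has length at most $23r_b$.

This ball contains the cylinder of radius $r_b/8$ whose axis runs from $y_b-\frac12r_be_3$ to $y_b$. We have $v(y_b)\ge v(y_b-\frac12r_be_3)$, so the mean of $1+\partial_3v$ over the cylinder is at least $\frac12$. Hence $1+\partial_3v\ge\frac14$ on a subset $Y_b$ of volume at least $cr_b^3$. At a.e.\ point of $\Phi^{-1}(Y_b)$, \eqref{doppler} gives $D(\nabla u)\le8$, and thus $|\nabla u-e_3|\le C\theta$. Together with \eqref{det} and \eqref{box}, this shows that $|\Phi^{-1}(Y_b)|\ge cs^3\theta^2r_b^3$ and that
\[
\tau_+\le23sr_b,\qquad|\ell-\ell(x_0)|<C_1\theta\qquad\text{a.e.\ in }\Phi^{-1}(Y_b)\,.
\]

Let $W_b$ be the union of all fibres outside $\mathcal F$ whose label lies in $B_{C_1\theta}(\ell(x_0))$ and whose upper end lies in $\Phi^{-1}(\overline{B_{24r_b}(y_b)})$. It contains almost all of $\Phi^{-1}(Y_b)$. Lemma \ref{lem:jac}(b) therefore gives
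\[
\mu(W_b)\ge cs\theta^2r_b\,.
\]
The intervals $[b-24r_b,b+24r_b]$ cover $[-1,1]$. By Vitali's lemma there is a disjoint subfamily with $\sum r_b\ge c$. The corresponding sets $W_b$ are disjoint, and so
\[
\nu\big(B_{C_1\theta}(\ell(x_0))\big)\ge cs\theta^2
\]
for all small $\theta$. Here $c$, $C_1$ and $s$ do not depend on $\theta$. This contradicts \eqref{small}.
\end{proof}

\section{Proof of Theorem \ref{thm:conics}}\label{sec:conics}
We begin with some classical facts about a pair of focal conics. By \eqref{string}, the $1$-Lipschitz function
\[
U(x)=\inf_{p\in P}\big(g(p)+|x-p|\big)
\]
equals $g$ on $P\cup Q$, and all segments $(p,q)$ are taut for it. Several of them meet at each end point, so they are maximal and hence pairwise disjoint.

Put $\hat p=(p,g(p))$ and $\hat q=(q,g(q))$. By \eqref{ellipse} and \eqref{parabola}, the tangent vectors $X$ of these two curves satisfy $\langle X,X\rangle>0$. Differentiating $\langle\hat q-\hat p,\hat q-\hat p\rangle=0$ shows that they are orthogonal to each other and to $\hat q-\hat p$. So these three vectors form a basis of $(\hat q-\hat p)^\perp$, which projects bijectively onto $\R^3$. It follows that the map $(\xi,\eta,t)\mapsto(1-t)p+tq$ has Jacobian $t(1-t)j(\xi,\eta)$ with $j>0$. The segments thus fill an open set on which $U$ is smooth. Varying $\xi$ and $\eta$ separately, we see that $\nabla^2U(x)$ has the eigenvalues $-1/|x-q|$, $1/|x-p|$ and $0$.

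\begin{proof}[Proof of Theorem \ref{thm:conics}]
Part (i), with $S=S^+\cup S^-$, follows from Lemma \ref{lem:long}, Lemma \ref{lem:key} and \eqref{cover}. For (ii), let $N$ be any set of positive measure on which $p(x),q(x)\in\Omega$. By Lemma \ref{lem:jac}(a) we have $\kappa_1<0<\kappa_2$ a.e.\ in $N$. After shrinking $N$ we may therefore assume that $p(N)\subset S^-_\delta$ and $q(N)\subset S^+_\delta$ for some $\delta$.

\medskip
{\bf 1.} Let $\pi$ be the image of Lebesgue measure on $N$ under $(p,q)$. A product of two balls of radius $r$ has $\pi$-measure at most $Cr^2$. Put a mass $r$ at the centre of each ball in \eqref{cover}, and let $\gamma^\pm$ be weak limits of the resulting measures along a sequence $r\to0$. Then
\[
\pi\le C\,\gamma^-\otimes\gamma^+\,.
\]
By \eqref{cover}, the marginals of $\pi$ give mass $O(r)$ to a ball of radius $r$. So the inequality remains true when we remove the atoms of $\gamma^\pm$.

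Choose a Borel set $I$ of pairs of end points of fibres which carries $\pi$ and on which the density of $\pi$ is positive. Write $I_p$ and $I^q$ for its sections. Discarding a null set, we may assume that $\gamma^-(I^q)>0$ whenever $I^q\ne\emptyset$. As in the counting argument of \cite{KST},
\[
\int\gamma^+(I_{p_1}\cap I_{p_2}\cap I_{p_3})\,\d(\gamma^-)^{\otimes3}=\int\gamma^-(I^q)^3\,\d\gamma^+(q)>0\,.
\]
Hence there are distinct points $p_1,p_2,p_3$ for which $Q'=I_{p_1}\cap I_{p_2}\cap I_{p_3}$ has positive $\gamma^+$-measure. Let $P'=\{p:\gamma^+(I_p\cap Q')>0\}$. This set contains the $p_i$, and $\pi(P'\times Q')>0$ by Fubini's theorem.

\medskip
{\bf 2.} From now on write $\hat x=(x,u(x))$, and let $\phi_p(X)=\langle X-\hat p,X-\hat p\rangle$. Then $\phi_p(\hat q)=0$ for $(p,q)\in I$. If three distinct fibres share their lower end, or their upper end, then the lifts of the other three ends lie on distinct generators of a light cone. In particular they are not collinear.

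It follows that $\{\phi_{p_1}=\phi_{p_2}=\phi_{p_3}\}$ is a two-dimensional affine plane, and it contains $\hat Q'$. For $p\in P'$, the affine function $\phi_p-\phi_{p_1}$ vanishes at three non-collinear points of this plane, and hence on all of it. Therefore
\begin{equation}\label{null}
\langle\hat q-\hat p,\hat q-\hat p\rangle=0\qquad\text{for all }p\in P',\ q\in Q'\,.
\end{equation}
Taking differences, we see that the affine hulls of $\hat P'$ and $\hat Q'$ are orthogonal. Both have dimension at least two, so both are planes. There are two cases.

Suppose first that $\langle\cdot,\cdot\rangle$ is nondegenerate on these planes. Then they meet in one point, which we take as the origin. The form is positive on one of them, and after replacing $u$ with $-u$ if necessary this is the plane of $\hat P'$. By \eqref{null}, $\langle\hat p,\hat p\rangle=b^2=-\langle\hat q,\hat q\rangle$ for some constant $b>0$. In suitable orthonormal coordinates on $\R^3$, the two planes are spanned by $(ae_1,c),(be_2,0)$ and by $(ce_1,a),(be_3,0)$, where $c\ge0$ and $a=\sqrt{b^2+c^2}$. This gives \eqref{ellipse}, the branch of the hyperbola being selected by $u(q)>u(p_1)$.

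Otherwise the directions of the planes share a null vector, say $k=(e_3,-1)$. After a translation and a rotation about $e_3$ we can write
\[
\hat p=(\xi e_1,0)+tk,\qquad\hat q=(\eta e_2,0)+t'k+f(e_3,1)
\]
with a constant $f$. Then \eqref{null} becomes $\xi^2+\eta^2+4f(t'-t)=0$. So $f\ne0$, and after a further translation along $k$ we have $t=\xi^2/4f$ and $t'=-\eta^2/4f$. Since $u(q)>u(p_1)$, we have $f>0$. This is \eqref{parabola}.

In both cases we have found a pair of focal conics with $P'\subset P$, $Q'\subset Q$ and $u=g$ on $P'\cup Q'$.

\medskip
{\bf 3.} We show that $u=g$ on all of $P\cap\Omega$. The compact set $Q_0=Q\cap S_\delta^+\cap\{u=g\}$ has positive length, because the segments from $P'$ to $Q'$ fill a positive volume. Let $P_0\subset P\cap\Omega$ be any compact arc. Let $Y_r$ be the set of points $x\in(p,q)$ with $p\in P_0$, $q\in Q_0$ and $|x-q|\le r$. By the Jacobian formula above, $|Y_r|\ge cr^2$.

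On $Y_r$ we have $\tau_+\le Cr$ by \eqref{near}. By Lemma \ref{lem:jac}(b) and (c), the points of $Y_r$ whose fibre does not end in $Q_0$ have volume at most
\[
Cr^2\mu\big(\{x:0<\dist(q(x),Q_0)\le Cr\}\big)=o(r^2)\,.
\]
So for small $r$ the set $Y=\{x\in Y_r:q(x)\in Q_0\}$ has positive measure. Let $x\in Y$ lie on the segment $(p,q)$. Since $u=U$ on $Q_0$ and both functions are $1$-Lipschitz,
\[
U(x)=u(q)-|x-q|\le u(x)=U(q(x))-|x-q(x)|\le U(x)\,.
\]
Thus $u=U$ on $Y$, and the first and second derivatives agree a.e.\ on $Y$. For a.e.\ $x\in Y$, the fibre through $x$ therefore runs along $(p,q)$, and $\kappa_2(x)=1/|x-p|$. As $[p,q]\subset\Omega$, Lemma \ref{lem:jac}(a) for $-u$ shows that this fibre cannot start between $p$ and $x$. Hence $u(p)=g(p)$.

So every arc of $P\cap\Omega$ contains a point with $u=g$, and by continuity $u=g$ on $P\cap\Omega$. By symmetry, $u=g$ on $Q\cap\Omega$. Now \eqref{string} shows that all segments from $P\cap\Omega$ to $Q\cap\Omega$ are taut. They are maximal, since $u$ is not differentiable at their end points.

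\medskip
{\bf 4.} Consider all pairs of focal conics for which every segment from $P\cap\Omega$ to $Q\cap\Omega$ is a fibre. For each pair these segments fill an open set, and countably many of these open sets cover the union of all of them. By Steps 1--3, this union meets every set $N$ as above in positive measure. It therefore contains a.e.\ $x$ with $p(x),q(x)\in\Omega$.
\end{proof}

\section{Proof of Theorem \ref{thm:dirichlet}}
Let $d$ be the signed distance to $\partial\Omega$, positive inside. Choose $\delta>0$ such that $d$ is smooth on $\{|d|\le2\delta\}$, and put $\Omega_1=\{d>-\delta\}$. We extend functions in $V_\Omega$ by $d$ to $\Omega_1$. The extension lies in $W^{2,2}(\Omega_1)$, and its energy is larger by $O(h^2)$. At $y+tn(y)$, with $y\in\partial\Omega$ and $-\delta<t<0$, the eigenvalues of $\nabla^2d$ are $0$ and $-k_i/(1-tk_i)$.

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
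{\bf 1.} Let $u_h\in V_\Omega$ have energy $O(h^2\ln\frac1h)$. By Theorem \ref{thm:compact}, a subsequence converges in $W^{1,4}$ to some $u\in\mathcal A(\Omega_1)$ with $u=d$ outside $\Omega$. The segment $\{y+tn:-\delta<t<0\}$ is part of a fibre, whose upper end we write as $y+T(y)n$. This fibre cannot return to $\partial\Omega$, where $u=0$, so it ends in $\overline\Omega$.

Lemma \ref{lem:jac}(a), applied in $\Omega_1\setminus\overline\Omega$, gives $k_1T=1$ for a.e.\ $y$. By continuity, $k_1\ge1/\operatorname{diam}\Omega$ everywhere, and
\[
u(y+tn)=t\qquad\text{for all }y\in\partial\Omega,\ 0\le t\le1/k_1(y)\,.
\]
Every $x\in\Omega$ has the form $y+d(x)n(y)$ with $d(x)\le1/k_1(y)$. Hence $u=d$, and the whole sequence converges.

On $\{k_1>k_2\}$ the focal map $y\mapsto y+n/k_1$ is smooth. Its derivatives in the principal directions $e_1,e_2$ are
\[
\partial_{e_1}(1/k_1)\,n\qquad\text{and}\qquad(1-k_2/k_1)\,e_2+\partial_{e_2}(1/k_1)\,n\,.
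\]
By Theorem \ref{thm:conics}(i), it sends a.e.\ point to a set of $\sigma$-finite length, so it is nowhere an immersion. This means that $\partial_{e_1}k_1=0$.

\medskip
{\bf 2.} If $\Omega$ is a ball, then $d\in V_\Omega$ and $E_h(d)=O(h^2)$, so $e(\Omega)=0$. For the converse, let $\Gamma$ be smooth, positive and nondecreasing on $(-\sqrt2,\sqrt2)$, equal to $1$ on $[-1,1]$ and equal to $(2-\sigma^2)^{\mp1/2}$ near $\pm\sqrt2$. Then $\psi=\sqrt{2-\sigma^2}\,\Gamma$ extends smoothly to $\R$. Put $F(A)=|A|\psi(\sigma)$. On $\{\det A=0\}$ we have $F\ge0$, and $\mathcal LF\ge0$ by \eqref{LF}. On that set $F$ vanishes only if $A=0$ or $\sigma=-\sqrt2$.

We apply Lemmas \ref{lem:scale} and \ref{lem:test} in $\Omega_1$ with $\phi=\chi(d)$, where $\chi$ increases from $0$ to $1$ on $[-\delta/2,-\delta/4]$. On the support of $\nabla\phi$ we have $\beta\to0$, $m\to\nabla d$ and $A\to\nabla^2d$ uniformly. Consequently
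\[
\int\chi'(d)\,F(\nabla^2d)\,\d x\le C\,e(\Omega)\,.
\]
If $e(\Omega)=0$, it follows that $k_1=k_2\ge0$ on $\partial\Omega$. Each component of $\partial\Omega$ is then a sphere with $\Omega$ on its inner side. Since $\Omega$ is connected, it is a ball.
\end{proof}

{\bf Remark.}
We have not determined the value of $e(\Omega)$ when it is finite and positive, nor the $\Gamma$-limit of $E_h/(h^2\ln\frac1h)$. Our results also make no claim about larger energies, such as the wall scaling $O(h)$ or the power laws predicted for Apollonian packings of focal conic domains in \cite{Bid}. Finally, \eqref{energy} describes the layers by a single-valued function, so dislocations and non-orientable layerings lie outside the model.

\end{document}
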